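\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Arg}{Arg}

\title{\sc delayed parabolic regularity for\\ lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip 8pt
\parindent 0pt
\maketitle

\begin{abstract}
Sobnack and Topping proposed that a curve shortening flow inherits the regularity of a neighbouring flow after a waiting time set by the area between them. We prove a form of this principle in every dimension, for embedded Lagrangian mean curvature flows in a Calabi--Yau manifold, with Viterbo's spectral norm in place of area. We assume no graphicality and no bound on volume, entropy or Lagrangian angle. In the cotangent bundle of a flat torus, a flow that starts with spectral norm $A$ and survives past time $C(n)A$ is from then on a graph, exists forever, and converges to the zero section. Its height is controlled from the sharp time $A/\pi$.
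\end{abstract}

\section{Introduction}

A Lagrangian submanifold of a Calabi--Yau $n$-fold stays Lagrangian when it moves with velocity equal to its mean curvature vector \cite{Sm}. For $n=1$ this is curve shortening flow. For a graph $y=Du(x)$ in $\mathbb C^n$ it is the equation
\begin{equation}\label{graph}
u_t=\sum_{j=1}^n\arctan\lambda_j(D^2u),
\end{equation}
where the $\lambda_j$ are the eigenvalues.

The usual regularity theory for this flow starts from control of area or of slope. The theorems of Brakke \cite{Br} and White \cite{Wh} need density ratios close to one. The smoothing theorems of Wang \cite{Wa} and Chau--Chen--He \cite{CCH} need a Lipschitz bound, and the stability theorem of Lee--Tsai \cite{LT} needs $C^1$-closeness to a minimal Lagrangian.

For curves, Sobnack and Topping \cite{ST1} found a much weaker source of regularity. They proposed that if two flows bound a region of area $A$, then the regularity of one controls that of the other after time $A/\pi$, and they proved this for a graph over a line. In \cite{ST2} they treated non-graphical curves with radial ends, in terms of the oscillation of a swept area. Their Harnack quantity is related to one that Neves \cite{N1} used for Lagrangian flows.

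To carry the principle to higher dimensions one needs a substitute for area. We use Viterbo's \emph{spectral norm} $\ga(L)$, defined in Section \ref{gf} for Lagrangians $L\subset T^*N$ that are Hamiltonian isotopic to the zero section. It has the units of area and is at most the Hofer distance to the zero section. For the graph of $du$ it equals $\osc u$, which for $n=1$ is the oscillation of the accumulated area of \cite{ST1}. A Lagrangian with tiny spectral norm can have arbitrarily large volume, height and Lagrangian angle, and arbitrarily many sheets. What we prove can be summarised as follows.

\begin{quote}
If two Lagrangian mean curvature flows start at spectral distance $A$, and one is regular, then after a time proportional to $A$ the other is a smooth graph over it, with estimates that depend on its initial data only through $A$.
\end{quote}

Throughout, a \emph{flow} is a smooth family of closed connected \emph{embedded} Lagrangians moving by mean curvature. We begin with a flat $n$-torus $M$ and the flat manifold $T^*M=M\times\R^n$, with coordinates $(x,y)$. Some delay is unavoidable, as in \cite[Theorem 1.1]{ST1}.

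\begin{prop}[No regularity before time $A/\pi$]\label{sharp}
Let $M=\R^n/\Z^n$ and $A>0$. There are graphical flows $L^j_t\subset T^*M$ with $\ga(L^j_0)=A$ such that $\max_{L^j_t}|y|\to\infty$ as $j\to\infty$, for every $t<A/\pi$.
\end{prop}

Indeed, take periodic functions $u^j(x_1)$ of oscillation $A$ with $u^j(1/j)-u^j(0)=A$. They evolve under \eqref{graph} for all time \cite{EH}, with $|u^j_t|<\pi/2$, so $\max|y|\ge j(A-\pi t)$.

After a longer wait, every flow is regular.

\begin{thm}[Delayed regularity]\label{main}
There are constants $C$ and $C_l$, depending only on $n$ and $l$, with the following property. Let $L_t\subset T^*M$, $t\in[0,T')$, be a flow with $L_0$ Hamiltonian isotopic to the zero section, and let $A=\ga(L_0)$. If $T'>CA$, then the flow extends to all $t\ge0$. For $t\ge CA$ it is the graph of $Du(\cdot,t)$, with
\[
|D^lu|\le C_l\,A\,t^{-l/2}\qquad\text{for all } l\ge1.
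\]
In particular $L_t$ converges smoothly to the zero section.
\end{thm}

The constants do not depend on the torus. The height is controlled earlier, from exactly the time in Proposition \ref{sharp}. Let $W:(0,\infty)\to(0,\infty)$ be the function whose graph is the curve shortening flow of a right-angled wedge at time $1$, and set
\[
\sigma(x)=\int_x^\infty W,\qquad \Psi=W\circ\sigma^{-1}:(0,\tfrac\pi2)\to(0,\infty).
\]

\begin{thm}[Height control from the sharp time]\label{height}
Let $L_t\subset T^*M$ be a flow with $L_0$ Hamiltonian isotopic to the zero section and $A=\ga(L_0)>0$. At every time $t>A/\pi$ at which the flow is defined,
\[
\max_{L_t}|y|\le t^{1/2}\,\Psi\Big(\frac A{2t}\Big).
\]
\end{thm}

This is the bound that \cite[Theorem 1.5]{ST1} gives for graphical curves. Nothing is lost in passing to non-graphical Lagrangians of any dimension.

Shelukhin \cite{Sh} proved Viterbo's conjecture for tori: $\ga(L)\le C(n)\max_L|y|$ when $M=\R^n/\Z^n$. (His spectral norm is defined by Floer theory and agrees with ours \cite{MO}.) Theorem \ref{main} therefore has a consequence in which no symplectic invariant is measured.

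\begin{cor}[A universal last singular time]
Let $M=\R^n/\Z^n$, and let $L_0\subset\{|y|\le1\}$ be Hamiltonian isotopic to the zero section. If its flow exists beyond a certain time $T(n)$, then it exists forever and converges smoothly to the zero section.
\end{cor}

Applying Theorem \ref{main} from times tending to $-\infty$ gives a Liouville theorem without an entropy hypothesis.

\begin{cor}[Ancient flows]
Let $L_t\subset T^*M$, $t\le0$, be a flow of Lagrangians Hamiltonian isotopic to the zero section. If $\liminf_{t\to-\infty}\ga(L_t)/|t|=0$, then every $L_t$ is the zero section.
\end{cor}

The ancient solution $\sinh y=e^{-t}\sin x$ shows that linear growth of $\ga$ cannot be allowed.

Finally we replace the zero section by an arbitrary flow $N_t$, $t\in[0,T]$, in an arbitrary Calabi--Yau manifold. Fix a smooth family of Weinstein charts $\Xi_t$. Each is a symplectic embedding of a neighbourhood of the zero section of $T^*N$ that takes the zero section onto $N_t$ and the fibres to submanifolds orthogonal to $N_t$.

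\begin{thm}[Delayed regularity relative to a given flow]\label{general}
There are $r_0>0$, $C$ and $C_l$, depending only on $N_t$, $\Xi_t$, the ambient manifold and $l$, with the following property. Let $L_t$, $t\in[0,T')$, $T'\le T$, be a flow with $L_t\subset\Xi_t(\{|y|<r_0\})$. Suppose that $\Xi_0^{-1}(L_0)$ is Hamiltonian isotopic in $T^*N$ to the zero section, with spectral norm $A$. If $T'>CA$, then the flow extends to $[0,T]$, and for $t\ge CA$ we have $L_t=\Xi_t(\operatorname{graph}du)$ with
\[
|\nabla^lu|\le C_l\,A\,t^{-l/2}\qquad\text{for all } l\ge1.
\]
\end{thm}

The proof describes $L_t$ by a generating function and writes the Lagrangian angle as an average of Morse indices (Section \ref{angle}). Minimax critical values then obey a maximum principle, although the flow itself has no avoidance principle. In Section \ref{heightsect} we use this to double variables and prove Theorem \ref{height}. In Section \ref{bars} we show that once the height is small, the redundant sheets of $L_t$, which are recorded by the finite bars of a barcode, cancel at a definite rate. Together these steps bring $L_t$ spectrally much closer to some new graph. Iteration proves Theorems \ref{main} and \ref{general} in Section \ref{iteration}.

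\begin{rmk}
These are a priori estimates. For $n\ge2$ singularities can form \cite{N2} and embeddedness can be lost. We show that neither first happens after time $CA$; we do not continue the flow through an earlier singularity. Nor do we find the best $C$. The hypotheses do hold for very wild data. For example, take a product of closed curves in cylinders, each with long thin spiralling fingers, which flows forever by \cite{Gr}, or any sufficiently small Hamiltonian perturbation of such a product.
\end{rmk}

\begin{rmk}
Several ideas come from earlier work. The link between the degree of an intersection point and the difference of Lagrangian angles underlies the uniqueness theorem of Thomas--Yau \cite{TY} and Joyce's programme \cite{J}. Li \cite{Li} made that uniqueness theorem quantitative for almost calibrated Lagrangians. The doubling of variables is a minimax version of the method of Kruzhkov \cite{Kr} and Andrews--Clutterbuck \cite{AC}. The final iteration follows the pattern of Savin's small perturbation theorem \cite{Sa}. The first two parts of Lemma \ref{static} are known in symplectic topology.
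\end{rmk}

\section{Generating functions and spectral invariants}\label{gf}

Homology has coefficients in $\Z_2$. Let $X$ be a closed connected manifold, possibly a point, and let $E=\R^m$. A smooth function $f$ on $X\times E$ is \emph{admissible} if $f-Q$ is bounded, with all its derivatives, for some nondegenerate quadratic form $Q$ on $E$. We write $q$ for the index of $Q$. In a \emph{family} $f_t$ we keep $Q$ fixed and require the same bounds for time derivatives, on compact time intervals. For large $R$, set
\[
H^a_*(f)=H_*(\{f<a\},\{Q<-R\}),\qquad\text{so that}\quad H^\infty_*(f)\cong H_{*-q}(X).
\]
Let $c_-(f)$ and $c_+(f)$ be the infima of those $a$ for which $H^a_k(f)\to H^\infty_k(f)$ is onto, for $k=q$ and $k=q+\dim X$ respectively. Put $\ga(f)=c_+(f)-c_-(f)$.

When $X$ is a point we write $c(f)$ for $c_\pm(f)$. In that case the \emph{boundary depth} $\beta(f)\ge0$ is the supremum of $b-a$ over all $a<b$ for which some class in $H^a_*(f)$ vanishes in $H^\infty_*(f)$ but not in $H^b_*(f)$; see \cite{U}. It is the length of the longest finite bar of $f$.

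We use the following standard facts \cite{V1,V2}.
\begin{itemize}
\item[(F1)] $c_\pm$ are monotone in $f$ and $1$-Lipschitz for the supremum norm.
\item[(F2)] $c_+(f)=-c_-(-f)$, and $\beta(f)=\beta(-f)$ when $X$ is a point.
\item[(F3)] Pulling $f$ back by a smooth map $X'\to X$ does not increase $c_+$ or decrease $c_-$. Also $c_+\big(f(x,\xi)+f'(x',\xi')\big)\le c_+(f)+c_+(f')$.
\item[(F4)] If $f$ is Morse, then $c_+(f)$ is the value of $f$ at a critical point of index $q+\dim X$.
\end{itemize}

Write $\nu(B)$ for the number of negative eigenvalues of a quadratic form $B$. A critical point with Hessian $B$ has \emph{weak index} $k$ if $\nu(B)\le k\le\nu(B)+\dim\ker B$. This condition is preserved under limits.

\begin{lem}[Maximum principle for minimax values]\label{mp}
Let $f_t$ be a family and $c_0\in[-\infty,\infty)$. Suppose that $\partial_tf_t\le0$ at every critical point of $f_t$ that has weak index $q+\dim X$ and value at least $c_0$. Then $\max\{c_+(f_t),c_0\}$ is nonincreasing.
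\end{lem}

\begin{proof}
Work on a compact time interval. Outside some compact set we have $|df_t|\ge1$. Choose a finite-dimensional space of compactly supported functions whose differentials span the cotangent space at each point of that set. By the theorems of Sard and Fubini, it contains arbitrarily small $\psi$ for which $f_t+\psi$ is Morse for almost every $t$.

The function $c(t)=c_+(f_t+\psi)$ is Lipschitz. Near a time at which $f_t+\psi$ is Morse, its finitely many critical points move smoothly, and by (F4) $c(t)$ is always the value at one of those of index $q+\dim X$. So for almost every $t$, the derivative $c'(t)$ equals $\partial_tf_t$ at such a point with value $c(t)$. By compactness, $c'(t)\le o(1)$ as $\psi\to0$, uniformly over these times with $c(t)\ge c_0$. Integrate and let $\psi\to0$.
\end{proof}

Now let $N$ be a closed connected $n$-manifold. A \emph{generating function} for an embedded Lagrangian $L\subset T^*N$ is an admissible $S$ on $N\times E$ such that $0$ is a regular value of $\partial_\xi S$ and $(x,\xi)\mapsto(x,\partial_xS)$ is a diffeomorphism from $\Sigma=\{\partial_\xi S=0\}$ onto $L$. We identify $\Sigma$ with $L$. If $L_0$ is Hamiltonian isotopic to the zero section, every Hamiltonian isotopy $L_t$ over a compact time interval has a family of generating functions $S_t$ \cite{Si,Th}. The \emph{spectral norm} $\ga(L)=\ga(S)$ does not depend on the choice of $S$ \cite{V1,Th}.

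Define
\[
u_S(x)=c(S(x,\cdot)),\qquad\beta(S)=\sup_x\beta(S(x,\cdot)).
\]
The function $u_S$ is the \emph{graph selector}. By (F3),
\begin{equation}\label{sel}
\osc u_S\le\ga(S).
\end{equation}
If $G$ is a smooth function on $N$, then $S-G$ generates the embedded Lagrangian $L-dG$. It has selector $u_S-G$, and $\beta(S-G)=\beta(S)$.

Part (i) below is a form of an inequality of Kislev--Shelukhin \cite{KS}. Part (ii) is a form of Viterbo's inverse reduction inequality \cite{V2}; see also \cite{BC}. We give proofs in our setting.

\begin{lem}\label{static}
Let $S$ be a generating function for $L$. Then:
\begin{itemize}
\item[(i)] $\beta(S)\le\ga(S)$;
\item[(ii)] $\ga(S)\le\osc u_S+2n\beta(S)$;
\item[(iii)] if $|y|\le h$ on $L$, for some metric on $N$, then $u_S$ is $h$-Lipschitz.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $D=S(x,\xi)-S(x,\xi')$ on $Y=N\times E\times E$. Its quadratic form has index $m$. Since $L$ is embedded, every critical point has $\xi=\xi'$, so $0$ is the only critical value. Fix $a<c_-(S)$ and $b>c_+(S)$, and put $U=\{D<a-b\}$. Then $H^m(Y,U)\cong H^m(Y,\{D\ll0\})\cong\Z_2$.

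We describe the generator in two ways. First, it is the Thom class of the diagonal $\{\xi=\xi'\}$, which misses $U$ and is transverse to the negative subspace of $Q(\xi)-Q(\xi')$. Second, by the choice of $a$ and $b$ and by (F2), the Thom classes of $Q$ and $-Q$ lift to classes
\[
\zeta\in H^q(N\times E,\{S<a\}),\qquad\zeta'\in H^{m-q}(N\times E,\{S>b\}).
\]
Since $U\subset\{S(x,\xi)<a\}\cup\{S(x,\xi')>b\}$, their product also gives the generator.

Let $f=S(x,\cdot)$. Suppose that a $k$-cycle $z$ at level $a_1$ vanishes in $H^\infty_k(f)$ but not in $H^{b_1}_k(f)$, where $b_1-a_1>b-a$. We may take $b_1$ to be a regular value. Write $z=\partial z'$. The class of $z'$ in $H_{k+1}(E,\{f<b_1\})$ does not come from $H^\infty_{k+1}(f)$. By duality there is an $(m-k-1)$-cycle $z^*$ in $\{f\ge b_1\}$, relative to $\{f\gg0\}$, which has intersection number $1$ with $z'$ and vanishes in $H^\infty_*(-f)$.

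The chain $\{x\}\times z'\times z^*$ has boundary in $U$, and its intersection number with the diagonal is $1$. But the product of $\zeta$ and $\zeta'$ vanishes on it. Indeed, if $b_1>b$, the whole chain lies in $\{S(x,\xi')>b\}$. Otherwise $a_1<a$, and the value is $\zeta(z')\zeta'(z^*)=0$. This contradiction shows that $\beta(S)\le b-a$.

(ii) Triangulate $N$ so finely that, for each $\xi$, the function $S(\cdot,\xi)$ varies by less than $\ep$ on the star of every simplex. Choose a point $x_\Delta$ in each simplex $\Delta$. For $\Delta$ of codimension $j$ we construct a relative $(q+j)$-chain $z_\Delta$ in
\[
\{S(x_\Delta,\cdot)<\max u_S+j\beta(S)+(2j+1)\ep\}.
\]
For $j=0$, take a cycle that generates $H^\infty_q$. For $j\ge1$, the sum of the $z_{\Delta'}$ over the simplices $\Delta'\supset\Delta$ of codimension $j-1$ is a cycle. It vanishes in $H^\infty_*$: for $j=1$ it is the sum of two generators, and for $j\ge2$ its degree exceeds $q$. By the definition of $\beta$, it is the boundary of a chain $z_\Delta$ at the required level.

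The chain $\sum_\Delta\Delta\times z_\Delta$ is a cycle representing the generator of $H^\infty_{q+n}(S)$. Letting $\ep\to0$ gives $c_+(S)\le\max u_S+n\beta(S)$. Apply the same bound to $-S$ and add.

(iii) Apply Lemma \ref{mp} to $S(x(t),\cdot)-ht$ along a unit-speed geodesic $x(t)$.
\end{proof}

\section{The Lagrangian angle as an averaged Morse index}\label{angle}

Let $\Pi$ be an inner product on $\R^n$, regarded as a degenerate form on $\R^n\oplus E$. Call a quadratic form $B$ on $\R^n\oplus E$ \emph{regular} if $E\cap\ker B=0$. The Hessian of a generating function at a point of $\Sigma$ is regular.

If $B$ is regular, then $\Pi+iB$ is invertible. For if $(\Pi+iB)v=0$, then $\bar v^T\Pi v=0$, so $v\in E\otimes\mathbb C$ and $Bv=0$. It follows that $B-\Pi\tan\phi$ is nondegenerate for all but finitely many $\phi\in(-\frac\pi2,\frac\pi2)$. Define
\[
I_\Pi(B)=\int_{-\pi/2}^{\pi/2}\nu(B-\Pi\tan\phi)\,d\phi,\qquad
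\theta_\Pi(B)=\pi\Big(\frac n2+q\Big)-I_\Pi(B).
\]
When $E=0$ we have $q=0$, and $\theta_\Pi(B)$ is the sum of the arctangents of the eigenvalues of $B$.

For an invertible complex symmetric matrix with nonnegative real part, let $\Arg\det$ be the sum of the arguments of its eigenvalues, each taken in $[-\frac\pi2,\frac\pi2]$. This function is continuous. It is unchanged by real congruence and is additive under taking Schur complements, as one sees by continuity on the convex set where the real part is positive definite. Then
\begin{equation}\label{argdet}
\Arg\det(\Pi+iB)=\frac\pi2(n+m)-I_\Pi(B).
\end{equation}
To check this, replace $\Pi$ by $\Pi+\ep\,\mathrm{Id}$, diagonalise both forms simultaneously, and let $\ep\to0$.

When $B|_E$ is nondegenerate, the Lagrangian plane generated by $B$ is the graph of the Schur complement of $B|_E$. So \eqref{argdet} shows that $\theta_\Pi(B)$ is the Lagrangian angle of this plane modulo $\pi$. By continuity the same holds for every regular $B$. Thus $\theta_\Pi$ is a smooth real-valued lift of the Lagrangian angle.

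\begin{lem}\label{algebra}
Let $B$ and $B'$ be regular forms on $\R^n\oplus E$ and $\R^n\oplus E'$.
\begin{itemize}
\item[(a)] If $B(w,\xi)-B'(w,\xi')\le0$ on a subspace of dimension $n+\dim E'+j$, where $j\in\Z$, then $I_\Pi(B)\ge I_\Pi(B')+\pi j$.
\item[(b)] If $\Pi'$ and $\Gamma$ are forms on $\R^n$ such that $\Pi'-\Pi$ and $\Gamma$ lie between $\pm\ep\Pi$, with $\ep\le\frac12$, then $|I_{\Pi'}(B+\Gamma)-I_\Pi(B)|\le C(n)\ep$.
\item[(c)] Let $E'=E$, let $e\in\R^n$ with $|e|\le1$, and let $\alpha\in\R$. If
\[
B(w+\tau e,\xi)-B'(w,\xi')-\alpha\tau^2\le0
\]
on a subspace of dimension $n+1+m$, then
\[
I_\Pi(B')-I_\Pi(B)\le2\arctan(2\min\{\alpha,0\}).
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) The form $(B-\Pi\tan\phi)\oplus(\Pi\tan\phi-B')$ is nonpositive on a copy of the given subspace, because the terms in $\Pi$ cancel there. For almost every $\phi$ it is nondegenerate, and then
\[
\nu(B-\Pi\tan\phi)+n+\dim E'-\nu(B'-\Pi\tan\phi)\ge n+\dim E'+j.
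\]
Integrate over $\phi$.

(b) The form $B+\Gamma-\Pi'\tan\phi$ lies between the forms $B-\Pi\tan\phi_\pm$, where $\tan\phi_\pm=\tan\phi\pm\ep(1+|\tan\phi|)$. We have $|\phi_\pm-\phi|\le C\ep$. The function $\phi\mapsto\nu(B-\Pi\tan\phi)$ is monotone with total variation at most $n$, so the claim follows.

(c) If $\alpha\ge0$, restrict to $\tau=0$ and use (a) with $j=0$. Suppose that $\alpha<0$. Put $w_1=w+\tau e$, and consider the form
\[
B''(w_1,(\tau,\xi'))=B'(w_1-\tau e,\xi')+\alpha\tau^2
\]
on $\R^n\oplus(\R\oplus E)$. In the coordinates $(w,\xi'),\tau$ we have
\[
\Pi+iB''=\begin{pmatrix}\Pi+iB'&e\\ e^T&|e|^2+i\alpha\end{pmatrix}.
\]
The Schur complement is $Z=|e|^2-\zeta+i\alpha$, where $\zeta=e^Tv$ and $v=(\Pi+iB')^{-1}e$. Since $\operatorname{Re}\zeta=\bar v^T\Pi v$, the Cauchy--Schwarz inequality gives $|\zeta|^2\le|e|^2\operatorname{Re}\zeta$. So $\zeta$, and hence $|e|^2-\zeta$, lies in the disc with diameter $[0,|e|^2]$.

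Therefore $Z$ lies in the disc of radius $\frac12$ centred at $\frac12+i\alpha$. This disc misses the origin, so $B''$ is regular. One tangent to it from the origin has argument $-\frac\pi2$, and its centre has argument $\arctan2\alpha$. Hence $\arg Z\le\frac\pi2+2\arctan2\alpha$. By \eqref{argdet},
\[
I_\Pi(B')-I_\Pi(B'')=\arg Z-\frac\pi2\le2\arctan2\alpha.
\]
Finally, $I_\Pi(B)\ge I_\Pi(B'')$ by (a) with $j=0$.
\end{proof}

\section{The evolution of the generating function}\label{evol}

We refer to the situation of Theorem \ref{main} as the \emph{flat setting}, with $N=M$, and to that of Theorem \ref{general} as the \emph{curved setting}. Constants may depend only on $n$ in the flat setting, and also on $N_t$, $\Xi_t$ and the ambient manifold in the curved setting. The letter $\La$ denotes constants that are zero in the flat setting.

The velocity of a Lagrangian isotopy corresponds to a closed one-form on the Lagrangian. For mean curvature flow this form is the differential of the Lagrangian angle. For a family of generating functions it is $d(\partial_tS|_\Sigma)$.

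In the flat setting the angle has a real lift at time $0$, by Section \ref{angle}, and hence at all times. So the flow is a Hamiltonian isotopy and has generating functions $S_t$. After adding a function of time, they satisfy $\partial_tS=\theta_g(D^2S)$ on $\Sigma$, where $g$ is the flat metric.

In the curved setting we work with $\Xi_t^{-1}(L_t)$, which we again call $L_t$. Let $g_t$ be the metric induced on $N$, and use its connection $\nabla$ to write tangent vectors to $T^*N$ as $(\dot x,\dot y)$. The ambient complex structure takes the vertical space at $(x,y)$ to a space $\{\dot y+\Gamma\dot x=0\}$, on which the ambient metric is some $\Pi(\dot x,\dot x)$. Modulo $\pi$, the angle of the plane generated by $B$ is then $\theta_\Pi(B+\Gamma)+\vartheta$, for a function $\vartheta(x,y,t)$ with values in $\R/\pi\Z$. On the zero section, $\Pi=g_t$, $\Gamma=0$, and $\vartheta$ is the angle of $N_t$.

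The velocity of the charts corresponds to a closed one-form on their domain. This form agrees with $d\vartheta$ on the zero section, because $N_t$ is a flow. So it equals $d\vartheta-db$ for a real function $b$ that vanishes on the zero section. As before, $L_t$ is a Hamiltonian isotopy. In both settings we obtain
\begin{equation}\label{eq}
\partial_tS=\theta_\Pi(\nabla^2S+\Gamma)+b\qquad\text{on }\Sigma.
\end{equation}
Here $\Pi,\Gamma,b$ are smooth functions of $(x,y,t)$ that equal $g_t,0,0$ when $y=0$. In the flat setting they take these values everywhere. A solution with $E=0$ is called \emph{graphical}. The zero function is one.

\begin{lem}[Spectral contraction]\label{contract}
If $S$ solves \eqref{eq} and $G$ is a graphical solution, then $\ga(S_t-G_t)$ is nonincreasing.
\end{lem}

\begin{proof}
At a critical point of $S-G$, both functions determine the same point $(x,y)$, and so the same $\Pi,\Gamma,b$. If the weak index is $n+q$, then Lemma \ref{algebra}(a) with $j=q$ gives $\partial_tS\le\partial_tG$. If it is $q$, the same lemma with the roles exchanged and $j=-q$ gives $\partial_tS\ge\partial_tG$. Apply Lemma \ref{mp} to $S-G$ and to $G-S$.
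\end{proof}

The next two sections use only an approximate form of \eqref{eq}. Given a fixed metric $g$ on $N$, call a family of generating functions of embedded Lagrangians a \emph{$\ka$-flow} if
\[
|\partial_tS-\theta_g(\nabla^2S)|\le\ka\qquad\text{on }\Sigma.
\]
Suppose that $S$ solves \eqref{eq} on $[t_1,t_2]$ and that $G$ is a graphical solution with $|\nabla^2G|\le\ep$. In the curved setting $|dG|\le C\ep$, since $N$ is compact. By Lemma \ref{algebra}(b), $S-G$ is a $\ka$-flow for the metric $g_{t_1}$, with
\begin{equation}\label{kappa}
\ka\le C\ep+\La(r_0+t_2-t_1),
\end{equation}
provided the right-hand side is small.

\section{Height control after the threshold time}\label{heightsect}

We recall from \cite[Lemma 4.1]{ST1} that $W$ is a convex decreasing diffeomorphism of $(0,\infty)$ with integral $\pi/2$, and that
\[
\arctan(-W'(x))=\tfrac12xW(x)+\sigma(x).
\]
This identity says that $p(x,t)=t\,\sigma(xt^{-1/2})$ solves $p_t=\arctan p_{xx}$. Since $W'\to0$ at infinity, l'H\^opital's rule gives $W^2/\sigma\to0$, that is,
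\begin{equation}\label{Psi}
\Psi(a)^2/a\to0\qquad\text{as }a\to0.
\end{equation}

Let $V$ be a vector field on $(N,g)$ with $|V|\le1$, and let $\varphi_s$ be its flow. For a generating function $S$, define an admissible function on $N\times E\times E$ by
\[
D_s=S(\varphi_s(x),\xi)-S(x,\xi').
\]
For a graph, $c_+(D_s)$ is the largest increment of the potential along $V$. In general it still detects every point of $L$.

\begin{lem}\label{detect}
We have $c_+(D_s)\ge s\max_Ly(V)-O(s^2)$ as $s\downarrow0$.
\end{lem}

\begin{proof}
Since $L$ is embedded, the critical set of $D_0$ is $\{(x,\xi,\xi):(x,\xi)\in\Sigma\}\cong L$. It is nondegenerate in the sense of Bott, because a null vector of the Hessian is a pair of tangent vectors to $\Sigma$ with the same image in $TL$. As this is the only critical manifold, the top class of $H^\infty_*(D_0)$ is represented by its descending manifold. So every cycle representing the top class meets the ascending manifold $Z$ of any given point $P\in L$.

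Take $P$ to maximise $y(V)$. On $Z$ we have $D_0\ge c\,d^2$, where $c>0$ and $d$ is the minimum of $1$ and the distance to $P$. Hence on $Z$,
\[
D_s\ge c\,d^2+s\big(\max_Ly(V)-Cd\big)-Cs^2\ge s\max_Ly(V)-C's^2.\qedhere
\]
\end{proof}

\begin{prop}\label{heightprop}
There is $\La=\La(g,V)$, equal to zero if $N$ is a flat torus and $V$ is constant, with the following property. Let $S_t$, $t\in[0,t_0]$, be a $\ka$-flow along which $|y|\le r$. If $a\in(0,\frac\pi2)$ and $a\ge\frac{\ga(S_0)}{2t_0}+\ka+\La r$, then
\[
y(V)\le t_0^{1/2}\Psi(a)+\La t_0\qquad\text{on }L_{t_0}.
\]
\end{prop}

Theorem \ref{height} is the flat case with $\ka=0$, applied to all constant unit vectors $V$.

\begin{proof}
We first build a barrier. Write $\ga_0=\ga(S_0)$ and $\ka'=a-\ga_0/2t_0$. Choose $x_0>0$ with $\sigma(x_0t_0^{-1/2})=a$, and fix $\ep>0$. For $s\ge0$ set
\[
\omega(s,t)=\ga_0+2\ka't-2p(x_0+\tfrac s2,t)+(\ep+\La t)s.
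\]
This is smooth for $t>0$ and continuous up to $t=0$, where it is at least $\ga_0$. We have $\omega_{ss}\le0$ and
\begin{equation}\label{barrier}
\omega_t=2\arctan(2\omega_{ss})+2\ka'+\La s.
\end{equation}
Since $2p(x_0+\frac s2,t)\le2ta\le\ga_0+2\ka't$, we also have $\omega\ge\ep s$. At the final time,
\begin{equation}\label{final}
\omega(0,t_0)=0,\qquad\omega_s(0,t_0)=t_0^{1/2}\Psi(a)+\ep+\La t_0.
\end{equation}

Let $b_0$ bound $|S_t|$ on $\Sigma$ for all $t\in[0,t_0]$. Choose $R$ with $\ep R>2b_0$, and let $\rho>0$ be small. Regard $[-\rho,R]$ as an arc of a long circle $\T$. Extend $\omega$ from $[0,R]$ to $\T$, keeping its regularity, so that
\[
\omega\ge-\rho,\qquad\omega(\cdot,0)\ge\ga_0-\rho,\qquad\omega>2b_0\ \text{ outside }(-\rho,R).
\]
Take a smooth $\varsigma:\T\to\R$ with $\varsigma(s)=s$ on $[-\rho,R]$. On $(N\times\T)\times E\times E$ consider
\[
\Phi_t=S_t(\varphi_{\varsigma(s)}(x),\xi)-S_t(x,\xi')-\omega(s,t).
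\]
By (F1)--(F3), $c_+(\Phi_0)\le\ga_0-(\ga_0-\rho)=\rho$.

A critical point of $\Phi_t$ determines points $P,P'\in L_t$, lying over $\varphi_{\varsigma(s)}(x)$ and $x$, whose covectors correspond under $\varphi_{\varsigma(s)}$. The critical value is $S_t(P)-S_t(P')-\omega$. It is negative if $s\notin(-\rho,R)$.

If $s\in(-\rho,0]$, then $P$ and $P'$ are at distance $O(\rho)$ in $T^*N$. The $L_t$ form a compact family of embedded submanifolds, so $S_t(P)-S_t(P')=o(1)$ as $\rho\to0$, uniformly in $t$. Hence there is $c_0\ge\rho$, tending to zero with $\rho$, such that every critical point with value at least $c_0$ has $s\in(0,R)$.

Consider such a point of weak index $n+1+m$. Let $\theta,\theta'$ be the values of $\theta_g(\nabla^2S_t)$ at $P,P'$. We claim that
\begin{equation}\label{claim}
\theta-\theta'\le2\arctan(2\omega_{ss})+\La(2r+s).
\end{equation}
Identify the two tangent spaces of $N$ by $d\varphi_s$, which preserves $V$. If $B,B'$ are the Hessians of $S_t$ at $P,P'$, then the Hessian of $\Phi_t$ is
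\[
B(w+\tau V,\xi)-B'(w,\xi')-\omega_{ss}\tau^2+\mathcal E(w,\tau).
\]
Here $\mathcal E$ is the covector $y$ of $P$ applied to the second derivative of $(x,s)\mapsto\varphi_s(x)$.

For a constant field on a flat torus, $\mathcal E=0$ and $d\varphi_s$ is an isometry, so \eqref{claim} is Lemma \ref{algebra}(c). In general, suppose first that $r+s$ is small. Then $|\mathcal E|\le Cr(|w|^2+\tau^2)$, and $d\varphi_s$ distorts the metric by at most $Cs$. Apply Lemma \ref{algebra}(c) with $B'+Crg$ in place of $B'$ and with $\alpha=\omega_{ss}+Cr$, and then apply Lemma \ref{algebra}(b). This gives \eqref{claim}. If $r+s$ is not small, restrict the Hessian to $\{w=0,\tau=0\}$, where it is nonpositive on a subspace of dimension $m$. Lemma \ref{algebra}(a) with $j=-n$ gives $\theta-\theta'\le n\pi$, which implies \eqref{claim} for large enough $\La$.

By \eqref{barrier} and \eqref{claim}, at these critical points
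\[
\partial_t\Phi_t\le\theta-\theta'+2\ka-\omega_t\le0.
\]
Lemma \ref{mp}, with continuity at $t=0$, gives $c_+(\Phi_{t_0})\le c_0$. Restrict to a fixed $s\in[0,R]$ using (F3), and let $\rho\to0$. We obtain $c_+(D_s)\le\omega(s,t_0)$ at time $t_0$. Now divide by $s$, let $s\downarrow0$ using Lemma \ref{detect} and \eqref{final}, and let $\ep\to0$.
\end{proof}

\section{Shrinking the bars}\label{bars}

A Lagrangian of small height may still have many sheets. A finite bar of $S(x,\cdot)$ pairs two sheets whose fibre indices differ by one. If both are nearly horizontal, their angles differ by about $\pi$, and the bar shrinks at that rate. We cannot assume that the sheets are nearly horizontal. Instead we measure the two ends of the bar against two different, nearly horizontal, test planes. Each gives the one-sided bound we need, and small height makes the two measurements almost agree.

\begin{prop}\label{barprop}
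There are $C(n)$ and $h_0(g)>0$, with $h_0=\infty$ for flat tori, such that the following holds. Let $S_t$, $t\in[t_1,t_2]$, be a $\frac14$-flow along which $|y|\le h$, where $0<h\le h_0$. If $t_2-t_1\ge\beta(S_{t_1})$, then $\beta(S_{t_2})\le C(n)h^2$.
\end{prop}

\begin{proof}
Fix $x_0\in N$. Let $\iota:\R^n\to N$ be a smooth $2$-Lipschitz map with bounded derivatives that equals $\exp_{x_0}$ on a ball about $0$ of radius depending only on $g$. For a flat torus take $\iota(w)=x_0+w$. Define $\mu>0$ by $2n\arctan\mu=\frac12$. Let $\chi:\R^n\to[0,4h^2]$ be smooth, constant outside a compact set, and equal to $\frac12|\eta|^2$ near $\{|\eta|\le2h\}$. Define admissible functions of $(w,\eta,\xi)\in\R^n\times\R^n\times E$ by
\[
f^0_t=S_t(\iota(w),\xi)-\eta\cdot w,\qquad f^\pm_t=f^0_t\pm\mu^{-1}\chi(\eta).
\]
With $d=8h^2/\mu$, we have $0\le f^+-f^0=f^0-f^-\le d/2$.

Write $S_t(\iota(w),\xi)=S_t(x_0,\xi)+w\cdot F_t(w,\xi)$. The substitution $\eta'=\eta-F_t$ turns $f^0_t$ into $S_t(x_0,\xi)-\eta'\cdot w$. Adding a nondegenerate quadratic form in new variables only shifts degrees, so $\beta(f^0_t)=\beta(S_t(x_0,\cdot))$.

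If $b-a>d$, then $\{f^-_t<a\}\subset\{f^+_t<b\}$. Let $\ell(t)$ be the supremum of $d$ and of all $b-a>d$ for which some class in $H^a_*(f^-_t)$ vanishes in $H^\infty_*$ but not in $H^b_*(f^+_t)$. The inclusions between sublevel sets give
\begin{equation}\label{ell}
\beta(f^0_t)\le\ell(t)\le\beta(f^0_t)+d.
\end{equation}
They also show that adding the same function $\psi$ to $f^+$ and $f^-$ changes $\ell$ by at most $2\sup|\psi|$. In particular $\ell$ is Lipschitz in $t$.

Suppose that $f^\pm$ are Morse and $\ell>d$. Then, for some $k$, we have $\ell=b-a$, where $a$ is a critical value of $f^-$ of index $k$ and $b$ is a critical value of $f^+$ of index $k+1$. To see this, take a limit $(a,b)$ of almost optimal pairs in a fixed degree $k$. If $a$ were not such a value, then $H^{a-\ep}_k(f^-)\to H^{a+\ep}_k(f^-)$ would be onto and we could lower $a$. If $b$ were not, then $H^{b-\ep}_k(f^+)\to H^{b+\ep}_k(f^+)$ would be injective and we could raise $b$.

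We now estimate how fast such critical values move. At a critical point of $f^\pm$, the point $(\iota(w),\xi)$ lies in $\Sigma$ and $\eta=\iota^*y$. So $|\eta|\le2h$ and $w=\pm\eta/\mu$. For $h\le h_0$, the point $w$ lies in the ball on which $\iota=\exp_{x_0}$. Let $B$ be the Hessian of $S_t(\iota(w),\xi)$ there, and let $\Pi$ be the Euclidean metric. By Lemma \ref{algebra}(b), after decreasing $h_0$ in the non-flat case,
\[
|\partial_tf^\pm-\theta_\Pi(B)|\le\tfrac12.
\]
The Hessian of $f^\pm$ is
\[
(B\mp\mu\Pi)(w,\xi)\pm\mu^{-1}|\eta\mp\mu w|^2.
\]
At a critical point of $f^+$ of weak index $k+1$, the form $B-\mu\Pi$ is therefore nonpositive on a subspace of dimension $k+1$. Lemma \ref{algebra}(a), applied to $B$ and $\mu\Pi$, gives
\[
\theta_\Pi(B)\le\pi(n+q-k-1)+n\arctan\mu.
\]
At a critical point of $f^-$ of weak index $k$, the form $B+\mu\Pi$ is nonnegative on a subspace of dimension $2n+m-k$. Lemma \ref{algebra}(a), applied to $-\mu\Pi$ and $B$, gives
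\[
\theta_\Pi(B)\ge\pi(n+q-k)-n\arctan\mu.
\]
So for any two such points, the difference of the time derivatives satisfies
\begin{equation}\label{rate}
\partial_tf^+-\partial_tf^-\le-\pi+\tfrac12+1<-1.
\end{equation}

As in the proof of Lemma \ref{mp}, add the same small $\psi$ to $f^+_t$ and $f^-_t$ so that both are Morse for almost every $t$. At almost every time at which the perturbed $\ell$ exceeds $d$, its derivative is $\partial_tf^+-\partial_tf^-$ at a pair of critical points of indices $k+1$ and $k$. By \eqref{rate} and compactness, this is at most $-1$ for small $\psi$. Letting $\psi\to0$ and using \eqref{ell}, we find
\[
\ell(t_2)\le\max\{d,\ \beta(S_{t_1})+d-(t_2-t_1)\}=d.
\]
Thus $\beta(S_{t_2}(x_0,\cdot))\le8h^2/\mu$ for every $x_0$.
\end{proof}

\section{Proof of delayed regularity}\label{iteration}

We need the standard smoothing estimate for graphs of small slope. There are $\ep_*>0$ and $T_*>0$ such that any smooth function with $|\nabla^2G|\le\ep_*$, prescribed at any time, starts a graphical solution of \eqref{eq} that exists for time $T_*$, or until time $T$. After an elapsed time $\tau$ it satisfies
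\[
|\nabla^2G|\le C\ep_*,\qquad|\nabla^lG|\le C_l\,\tau^{1-l/2}\quad(l\ge3).
\]
In the flat setting this is \cite[Theorem 1.1]{CCH}, with $\ep_*=\frac12$ and $T_*=\infty$. For the curved setting, where $T_*$ is finite, see \cite{Wa}. It also follows from Bernstein's method: \eqref{eq} is then a smooth parabolic equation solved by $G=0$, and the maximum principle applies to $|dG|^2+|\nabla^2G|^2$ while this is small, and then to $\tau|\nabla^3G|^2(C\ep_*^2+|\nabla^2G|^2)$.

The difference of two such solutions $G,G'$ satisfies a linear uniformly parabolic equation with no zeroth-order term. The bounds above control its coefficients in a scale-invariant way. The maximum principle and interior Schauder estimates give, after an elapsed time $\tau\le T_*$,
\begin{equation}\label{schauder}
|\nabla^l(G'-G)|\le C_l\,\tau^{-l/2}\osc(G'-G)\big|_{\tau=0}\qquad(l\ge1).
\end{equation}

\begin{prop}[Improvement of the spectral distance]\label{improve}
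There are $K\ge2$, $\ep_0\in(0,\ep_*/2]$ and $\de_0,r_0>0$, with $\de_0=r_0=\infty$ in the flat setting, such that the following holds for $0<\de\le\de_0$. On $[t_1,t_1+K\de]$, let $S$ solve \eqref{eq} with $|y|<r_0$, and let $G$ be a graphical solution with $|\nabla^2G|\le\ep_0$. Suppose that $\ga(S-G)\le\de$ at time $t_1$. Then at time $t_1+K\de$:
\begin{itemize}
\item[(a)] $|y-dG|\le\de^{1/2}$ on $L$;
\item[(b)] there is a smooth function $G'$ with $|\nabla^2G'|\le\ep_*$ and $\ga(S-G')\le\de/8$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\eta\in(0,1)$ be a small constant, fixed below. Put $\tilde S=S-G$ and $t_2=t_1+K\de$. By Lemma \ref{contract}, $\ga(\tilde S_t)\le\de$ throughout.

We apply Proposition \ref{heightprop} to $\tilde S$. In the flat setting we use all constant unit vector fields. In the curved setting we use a fixed finite set of vector fields, closed under change of sign, that spans every tangent space. Given $K$, by \eqref{kappa} we may take $\ep_0$, $r_0$ and $\de_0$ so small that $\ka+\La r\le\min\{1/K,1/4\}$ in that proposition. For $t\in[t_2-\de,t_2]$ we may then take $a=2/K$, and we obtain
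\[
|y-dG|\le C\big((K\de)^{1/2}\Psi(2/K)+\La K\de\big)\qquad\text{on }L_t.
\]
By \eqref{Psi}, the right-hand side is at most $h:=\eta\de^{1/2}$ if we first choose $K$ large and then $\de_0$ small. This proves (a).

By Lemma \ref{static}(i), $\beta(\tilde S_{t_2-\de})\le\de$. So Proposition \ref{barprop}, applied on $[t_2-\de,t_2]$, gives $\beta(\tilde S_{t_2})\le Ch^2$.

By Lemma \ref{static}(iii), the selector $u$ of $\tilde S_{t_2}$ is $h$-Lipschitz. Mollify it at scale $Ch/\ep_*$ to get a smooth $v$ with $|u-v|\le Ch^2$ and $|\nabla^2v|\le\ep_*/2$. Set $G'=G_{t_2}+v$. Lemma \ref{static}(ii) gives
\[
\ga(S_{t_2}-G')\le\osc(u-v)+2n\beta(\tilde S_{t_2})\le Ch^2=C\eta^2\de.
\]
The last constant does not depend on $\eta$ or $K$. Fixing $\eta$ with $C\eta^2\le\frac18$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
We use only that $\ga(S_0)\le A$, so we may assume $A>0$. Fix a time $t\ge CA$ at which the flow is defined, and let $\tau=\min\{t,T_*\}$. In the curved setting $t\le T$, so $\tau$ is comparable to $t$. By taking $C$ large, we can arrange in both settings that $A\le\de_0$ and that $A/\tau$ is as small as we like. Put
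\[
\de_k=8^{-k}A,\qquad\tau_k=2^{-k}\tau,\qquad t_k=t-\tau_k.
\]
We may assume that $K\de_k\le\tau_k/4$ for all $k\ge0$.

We construct graphical solutions $G^k$ on $[t_k,t]$ such that, on this interval,
\begin{equation}\label{induct}
\ga(S-G^k)\le\de_k,\qquad|\nabla^2G^k|\le C'\frac A\tau\sum_{j<k}4^{-j},
\end{equation}
for a constant $C'$ independent of $k$. Since $A/\tau$ is small, the second bound is at most $\ep_0$. By Lemma \ref{contract} we can take $G^0=0$.

Given $G^k$, apply Proposition \ref{improve} on $[t_k,t_k+K\de_k]$. Let $G^{k+1}$ be the graphical solution that starts from the resulting function $G'$ at time $t_k+K\de_k$. It exists up to time $t$, and $\ga(S-G^{k+1})\le\de_{k+1}$ by Lemma \ref{contract}. By \eqref{sel}, at the starting time
\[
\osc(G^{k+1}-G^k)\le\osc(u_S-G^{k+1})+\osc(u_S-G^k)\le2\de_k.
\]
At least time $\tau_k/4$ elapses before $t_{k+1}$. So \eqref{schauder} gives, on $[t_{k+1},t]$,
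\begin{equation}\label{cauchy}
|\nabla^2(G^{k+1}-G^k)|\le C'\frac{\de_k}{\tau_k}=C'4^{-k}\frac A\tau.
\end{equation}
This completes the induction.

By \eqref{cauchy}, after subtracting constants, the functions $G^k(\cdot,t)$ converge in $C^2$ to a function $u$ with $|\nabla^2u|\le2C'A/\tau$. Proposition \ref{improve}(a), applied on $[t-K\de_k,t]$, shows that $|y-dG^k|\le\de_k^{1/2}$ on $L_t$. Hence $L_t$ is contained in the graph of $du$. Both are closed connected $n$-manifolds, so they coincide, and $u$ is smooth.

We have shown that $L_t$ is a graph with $|\nabla^2u|\le\ep_*$ whenever $t\ge CA$. Its potential has oscillation at most $A$, by Lemma \ref{contract} and \eqref{sel}. Now double $C$, and apply \eqref{schauder} to this potential and the zero solution, starting at time $t-\min\{t/2,T_*\}$. This gives $|\nabla^lu|\le C_lAt^{-l/2}$ for all $l\ge1$.

These bounds are uniform up to time $T'$, so the flow continues as a graph. In the curved setting it stays in $\{|y|<r_0\}$ if $C$ is large, because $|du|\le C_1At^{-1/2}\le C_1T^{1/2}/C$. The argument therefore applies at all later times, and the flow extends to $[0,\infty)$ in the flat setting and to $[0,T]$ in the curved setting.
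\end{proof}

\end{document}
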